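\documentclass[twoside,a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{titlesec}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\titleformat{\section}{\centering\bfseries\large}{\thesection.}{0.5em}{}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{0.5em}{}[.]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\N}{\mathrm{N}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\disc}{disc}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Gcal}{\mathcal{G}}
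\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\afrak}{\mathfrak{a}}
\newcommand{\bfrak}{\mathfrak{b}}
\newcommand{\pfrak}{\mathfrak{p}}
\newcommand{\lfrak}{\mathfrak{l}}
\newcommand{\pbf}{\mathbf{p}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[thm]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\newtheorem*{ex}{Example}
\numberwithin{equation}{section}

\begin{document}
\title{A power saving for twisted torus periods in thin families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Duke's equidistribution theorem with a power saving for almost all orders $\Z[x]/(f)$ of any degree $n\geq 3$. The estimate is uniform over the twists by all characters of the packet. It holds in the thin families where the first two coefficients of $f$ are prescribed, or where the constant term is $\pm1$. We deduce the same estimate for the maximal orders of almost all number fields of degree $n$, ordered by their smallest integral generator.
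\end{abstract}

\tableofcontents

\section{Introduction}

An order of degree $n$ determines finitely many compact orbits of a maximal torus in the space of lattices of $\R^n$, one for each ideal class. Their union is called the packet of the order. For $n=2$, packets were studied by Linnik \cite{Lin}, and Duke \cite{Duk} proved that they equidistribute with an error that is a negative power of the discriminant. His proof identifies the periods of an automorphic form over the packets with Fourier coefficients of a form of half-integral weight.

For $n\geq 3$, the main tool has been measure rigidity. Einsiedler--Lindenstrauss--Michel--Venkatesh \cite{ELMV1,ELMV2} proved equidistribution for cubic fields, and Khayutin \cite{Kha} obtained entropy bounds in higher degree. Lemke Oliver--Thorner--Zaman \cite{LTZ} proved equidistribution for almost all totally real $S_n$-fields of prime degree $n$. The recent preprint \cite{OAI} treats totally real quartic fields without a quadratic subfield. These results give no rate. In another direction, Dang--Li \cite{DL} obtained a power saving for the union of all periodic tori up to a given size. The problem is to obtain a power saving for a single packet, as Duke did.

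We solve this problem for almost all packets, in every degree and signature. The exceptional set is itself smaller by a power, and it remains so inside two kinds of thin families. The bound also holds for all twisted periods at once, so that it applies to small parts of a packet.

\subsection{Packets} Fix $n\geq 3$. Let $G=\{g\in\GL_n(\R) : |\det g|=1\}$, and let
\[
X=G/\GL_n(\Z)
\]
be the space of lattices of covolume one in $\R^n$, with its invariant probability measure $\mu$. The inner product $\tr(UV^t)$ defines a right-invariant metric on $G$, hence a distance $d$ on $X$. For $\varphi\colon X\to\R$, let $\|\varphi\|_{\Lip}$ be the maximum of $\sup|\varphi|$ and the Lipschitz constant of $\varphi$. We evaluate $\varphi$ on an arbitrary lattice by first rescaling it to covolume one.

Let $\Ocal$ be an order in a number field $F$ of degree $n$. Choose an isomorphism of algebras
\[
\iota\colon F\otimes\R\longrightarrow E=\R^{r_1}\times\C^{r_2}=\R^n.
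\]
We view $E$ as a subalgebra of $\Mat_n(\R)$ and put $T=E\cap G$. The \emph{packet} $Y_\Ocal\subset X$ consists of the lattices $x\,\iota(\afrak)$ of covolume one, where $x\in E^\times$ and $\afrak$ is an invertible fractional ideal of $\Ocal$. Multiplication of lattices, followed by rescaling, makes it a compact abelian group:
\[
1\longrightarrow T/\Ocal^\times\longrightarrow Y_\Ocal\longrightarrow \mathrm{Pic}(\Ocal)\longrightarrow 1.
\]
Let $\nu_\Ocal$ be its Haar probability measure. We define the \emph{twisted discrepancy}
\begin{equation}\label{discrepancy}
\Delta(\Ocal)=\sup_{\chi}\ \sup_{\|\varphi\|_{\Lip}\leq 1}\left|\int_{Y_\Ocal}\bigl(\varphi-\mu(\varphi)\bigr)\chi\,d\nu_\Ocal\right|,
\end{equation}
where $\chi$ runs over all continuous characters of $Y_\Ocal$. Changing $\iota$ moves the packet by an isometry of $X$, so $\Delta(\Ocal)$ does not depend on $\iota$. The term $\chi=1$ measures the equidistribution of the packet.

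\subsection{Thin families} For $H\geq 1$, let $\Fcal(H)$ be the set of polynomials
\[
f=x^n+a_1x^{n-1}+\cdots+a_n\in\Z[x],\qquad |a_i|\leq H^i.
\]
A \emph{family} is a nonempty subset $\Gcal\subset\Fcal(H)$ of one of the following types.
\begin{enumerate}
\item[(I)] All $f\in\Fcal(H)$ with prescribed values of $a_1$ and $a_2$. We put $\kappa=3$.
\item[(II)] All $f\in\Fcal(H)$ with a prescribed value $a_n\in\{\pm1\}$. We put $\kappa=n$.
\end{enumerate}
In both cases $\#\Gcal\asymp H^{N-\kappa}$, where $N=n(n+1)/2$.

\begin{thm}\label{main}
There is a constant $\delta>0$, depending only on $n$, with the following property. In every family $\Gcal\subset\Fcal(H)$, all but $O(H^{-\delta}\#\Gcal)$ of the polynomials $f$ are irreducible and satisfy
\[
\Delta\bigl(\Z[x]/(f)\bigr)\leq H^{-\delta}.
\]
The implied constant depends only on $n$.
\end{thm}

\noindent Since $|\disc f|\ll H^{n(n-1)}$, this is a power saving in the discriminant.

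\begin{ex}
For $n=3$, a family of type (I) has a single parameter. The theorem applies, for each positive integer $t$, to the polynomials $x^3-tx-m$ with $|m|\leq t^{3/2}$.
\end{ex}

The uniformity in $\chi$ has the following consequences.

\begin{cor}\label{cor}
Let $f$ satisfy the conclusion of Theorem \ref{main}, and let $\Ocal=\Z[x]/(f)$.
\begin{enumerate}
\item Let $\nu'$ be the invariant probability measure on a coset of a closed subgroup of index $k$ in $Y_\Ocal$. Then $|\nu'(\varphi)-\mu(\varphi)|\leq kH^{-\delta}\|\varphi\|_{\Lip}$ for all $\varphi$. In particular, if $\#\mathrm{Pic}(\Ocal)\leq H^{\delta/2}$, then each single $T$-orbit in the packet equidistributes with error $H^{-\delta/2}$.
\item Fix $\varphi\neq0$ with $\|\varphi\|_{\Lip}<\infty$ and $\mu(\varphi)=0$, for instance a real-valued cusp form. If $H$ is large, then $\int\varphi\chi\,d\nu_\Ocal\neq0$ for $\gg_\varphi H^{2\delta}$ characters $\chi$.
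\end{enumerate}
\end{cor}

\subsection{Number fields} For a number field $F$, let $s(F)$ be the least value of $\max_\sigma|\sigma(\alpha)|$ over the algebraic integers $\alpha$ that generate $F$. This ordering of fields was considered by Ellenberg--Venkatesh \cite{EV}. Bhargava--Shankar--Wang \cite{BSW} proved that
\begin{equation}\label{field count}
\#\{F : [F:\Q]=n,\ s(F)\leq H\}\asymp H^{N-1}
\end{equation}
for large $H$, where fields are counted up to isomorphism.

\begin{thm}\label{fields}
There is a constant $\delta>0$, depending only on $n$, such that all but a proportion $O(H^{-\delta})$ of the fields $F$ of degree $n$ with $s(F)\leq H$ satisfy
\[
\Delta(\Ocal_F)\leq|\disc\Ocal_F|^{-\delta}.
\]
\end{thm}

\begin{rmk}
We do not obtain a power saving for every field, nor for almost all fields ordered by discriminant. The exponents are small and we have not optimized them. The implied constants are ineffective, because we use the Brauer--Siegel theorem.
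\end{rmk}

\subsection{Overview} In Section \ref{sec packets}, we bound all twisted periods by the integral of one nonnegative function $\Bcal_\varphi$ of a lattice with an endomorphism. Translating a period by small ideals before applying the Cauchy--Schwarz inequality is an idea of Venkatesh \cite{Ven}. We apply it twice, as in the box norm of Gowers \cite{Gow}, and this removes the character. In Section \ref{sec counting}, we sum $\Bcal_\varphi$ over all integer matrices whose characteristic polynomial lies in the family. For type (I), this uses the theta series of the quadratic form $\tr(A^2)$. The theorems are deduced in Section \ref{sec periods}. Our passage from a whole family to most of its members is a quantitative form of an argument by ergodicity, of the kind used by Aka--Einsiedler \cite{AE} for $n=2$.

Implied constants depend on $n$, and on $\epsilon$ and $\theta$ where these occur. We may always assume that $H$ is large. We write $e(x)=e^{2\pi ix}$, and $\|A\|$ for the Hilbert--Schmidt norm of a matrix.

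\section{Packets and their translates}\label{sec packets}

\subsection{The volume and the cusp} Fix a Haar measure on $T$ for each signature. It induces a measure $\vol$ on $Y_\Ocal$, which is proportional to $\nu_\Ocal$. For $0<\sigma\leq1$, let $X_\sigma\subset X$ be the set of lattices with no nonzero vector shorter than $\sigma$. By Siegel's mean value formula we have $\mu(X\smallsetminus X_\sigma)\ll\sigma^n$. By reduction theory, each $\Lambda\in X_\sigma$ can be written
\begin{equation}\label{reduction}
\Lambda=g\Z^n,\qquad \|g\|\ll\sigma^{1-n},\qquad\|g^{-1}\|\ll\sigma^{-1}.
\end{equation}
The next lemma is standard; compare \cite{ELMV1,ELMV2}.

\begin{lem}\label{volume}
Let $\Ocal$ be an order in a field of degree $n$, and let $D=|\disc\Ocal|$. Then
\[
\vol(Y_\Ocal)\gg D^{1/2-\epsilon}\qquad\text{and}\qquad\nu_\Ocal(X\smallsetminus X_\sigma)\ll\sigma^nD^\epsilon.
\]
\end{lem}

\begin{proof}
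Let $I=[\Ocal_F:\Ocal]$. The map $\Lambda\mapsto\Ocal_F\Lambda$ induces a $T$-equivariant covering $Y_\Ocal\to Y_{\Ocal_F}$ of degree
\[
[\widehat{\Ocal}_F^\times:\widehat{\Ocal}^\times]\geq I\prod_{p\mid I}(1-1/p)^n\gg I^{1-\epsilon}.
\]
The volume of $Y_{\Ocal_F}$ is comparable to the class number times the regulator. It is $\gg|\disc\Ocal_F|^{1/2-\epsilon}$ by the Brauer--Siegel theorem in fixed degree \cite{Bra}. This gives the first bound.

For the second, let $Z(s)=\sum_\bfrak\N(\bfrak)^{-s}$, summed over the invertible ideals $\bfrak\subseteq\Ocal$. Its Euler factor at $p\nmid I$ is that of $\zeta_F$. At $p\mid I$, the factor is $\sum_x|\N(x)|_p^s$, where $x$ runs over $(\Ocal_p\cap F_p^\times)/\Ocal_p^\times$. The cosets $x\Ocal_p^\times$ are disjoint subsets of $\Ocal_p$, of relative additive measure at least $|\N(x)|_p(1-1/p)^n$. So for $s\geq1$ this factor is at most $(1-1/p)^{-n}$, and $Z(1+\epsilon)\ll D^\epsilon$.

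If $\Lambda\in Y_\Ocal$ and $0\neq v\in\Lambda$, then $\Lambda=v\,\iota(\bfrak^{-1})$ for a unique invertible ideal $\bfrak\subseteq\Ocal$. Comparing covolumes shows that $v=s_\bfrak t$, where $t\in T$ and $s_\bfrak>0$ is given by $s_\bfrak^n=2^{r_2}\N(\bfrak)D^{-1/2}$. Thus the pairs $(\Lambda,v)$ correspond bijectively and $T$-equivariantly to the pairs $(\bfrak,t)$. The set $\{t\in T:|t|\leq y\}$ is empty for $y<1$, and has measure $\ll(\log 2y)^{n-1}\ll y^{n(1+\epsilon)}$ for $y\geq1$. Hence
\[
\vol(Y_\Ocal\smallsetminus X_\sigma)\ll\sum_\bfrak(\sigma/s_\bfrak)^{n(1+\epsilon)}\ll\sigma^nD^{(1+\epsilon)/2}Z(1+\epsilon).
\]
It remains to divide by $\vol(Y_\Ocal)$ and to adjust $\epsilon$.
\end{proof}

\subsection{Lattices with an endomorphism} Let
\[
\Xcal=\{(\Lambda,A) : \Lambda\in X,\ A\in\Mat_n(\R),\ A\Lambda\subseteq\Lambda\}.
\]
This is a covering space of $X$, and $\mu$ lifts to a measure $\widetilde\mu$ given by
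\[
\int_\Xcal\Psi\,d\widetilde\mu=\int_X\sum_{A}\Psi(\Lambda,A)\,d\mu(\Lambda).
\]
The group $G$ acts on $\Xcal$ by $u(\Lambda,A)=(u\Lambda,uAu^{-1})$.

Let $f\in\Z[x]$ be monic and irreducible of degree $n$. Fix $\iota$ for the field $\Q[x]/(f)$, and write $\alpha$ both for the class of $x$ and for its image in $E\subset\Mat_n(\R)$. For an order $\Ocal\supseteq\Z[\alpha]$, put
\[
\Xcal(f,\Ocal)=G\cdot\bigl(Y_\Ocal\times\{\alpha\}\bigr)\subset\Xcal.
\]
These sets are pairwise disjoint. Indeed, a point $(\Lambda,A)$ determines $f$ as the characteristic polynomial of $A$, and $\Ocal$ as the ring of multipliers of $\Lambda$ in $\Q[A]$.

The centralizer of $\alpha$ in $G$ is $T$. So $\Xcal(f,\Ocal)$ is a disjoint union of copies of $G/\Ocal^\times$, one for each $T$-orbit in $Y_\Ocal$. For $\Psi\geq0$ we obtain
\begin{equation}\label{unfolding}
\int_{\Xcal(f,\Ocal)}\Psi\,d\widetilde\mu=\vol(Y_\Ocal)\int_{G/T}\int_{Y_\Ocal}\Psi(u\Lambda,u\alpha u^{-1})\,d\nu_\Ocal(\Lambda)\,du,
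\end{equation}
where $du$ is an invariant measure on $G/T$ that depends only on the signature.

\subsection{The box sum} Let $(\Lambda,A)\in\Xcal$ and let $p$ be a prime. Each simple root $\rho\in\Z/p\Z$ of the characteristic polynomial of $A$ gives a sublattice
\[
p\Lambda+(A-\rho)\Lambda
\]
of index $p$, and different roots give different sublattices. Let $\Hcal_p(\Lambda,A)$ be the set of these sublattices. It has at most $n$ elements.

For a large parameter $P$, let $\Pcal$ and $\Pcal'$ be the sets of primes in $(P,2P]$ and $(2P,4P]$, and put $M=P/\log P$. Let $\Hcal$ and $\Hcal'$ be the unions of the sets $\Hcal_p(\Lambda,A)$ over $\Pcal$ and over $\Pcal'$. Their cardinalities $M_1(f)$ and $M_2(f)$ depend only on the characteristic polynomial $f$ of $A$. We call $f$ \emph{rich} if both are at least $M/2$. For $\varphi\colon X\to\R$, we define
\begin{equation}\label{box}
\Bcal_\varphi(\Lambda,A)=\sum_{\Lambda_1,\Lambda_2\in\Hcal}\Bigl(\sum_{\Lambda'\in\Hcal'}\varphi(\Lambda_1\cap\Lambda')\,\varphi(\Lambda_2\cap\Lambda')\Bigr)^2\geq0.
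\end{equation}

\begin{prop}\label{amplification}
Let $f$ be irreducible and rich, let $\Ocal\supseteq\Z[\alpha]$, and let $\varphi\colon X\to[-1,1]$ be continuous. Suppose that $\nu_\Ocal(X\smallsetminus X_\beta)\leq\beta$, and that $|\int\varphi\chi\,d\nu_\Ocal|\geq2\beta$ for some character $\chi$ of $Y_\Ocal$. Then
\[
\int_{Y_\Ocal\cap X_\beta}\Bcal_\varphi(\Lambda,\alpha)\,d\nu_\Ocal(\Lambda)\geq(\beta M/2)^4.
\]
\end{prop}

\begin{proof}
Let $\rho$ be a simple root of $f$ modulo $p$. By Hensel's lemma, it splits off a direct factor $\Z_p$ from $\Z_p[\alpha]$, and hence from $\Ocal_p$. It follows that the ideal $\pfrak=p\Ocal+(\alpha-\rho)\Ocal$ is invertible. The sublattice attached to $\rho$ is $\pfrak\Lambda$, and after rescaling, $\Lambda\mapsto\pfrak\Lambda$ is a translation of the group $Y_\Ocal$.

Let $\pfrak$ run over the $M_1$ ideals obtained from $\Pcal$, and let $\lfrak$ run over the $M_2$ ideals obtained from $\Pcal'$. By translation invariance,
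\[
M_1M_2\int\varphi\chi\,d\nu_\Ocal=\int S\chi\,d\nu_\Ocal,\qquad S(\Lambda)=\sum_{\pfrak,\lfrak}\chi(\pfrak)\chi(\lfrak)\varphi(\pfrak\lfrak\Lambda).
\]
Since $|S|\leq M_1M_2$, the hypotheses give $\int_{Y_\Ocal\cap X_\beta}|S|\,d\nu_\Ocal\geq\beta M_1M_2$. We have $\pfrak\lfrak\Lambda=\pfrak\Lambda\cap\lfrak\Lambda$, so two applications of the Cauchy--Schwarz inequality yield
\[
|S(\Lambda)|^2\leq M_2\sum_{\pfrak_1,\pfrak_2}\Bigl|\sum_\lfrak\varphi(\pfrak_1\lfrak\Lambda)\varphi(\pfrak_2\lfrak\Lambda)\Bigr|\leq M_1M_2\,\Bcal_\varphi(\Lambda,\alpha)^{1/2}.
\]
By H\"older's inequality, the integral in the statement is at least $\beta^4M_1^2M_2^2$.
\end{proof}

\subsection{Hecke operators} For a squarefree integer $k$, let $X(k)$ be the space of pairs $(\Lambda,\Lambda_0)$, where $\Lambda\in X$ and $\Lambda_0\subseteq\Lambda$ has index $k$. We give it its invariant probability measure. For a prime $\ell\nmid k$, let $T_\ell\psi(\Lambda,\Lambda_0)$ be the average of $\psi(\Lambda',\Lambda_0\cap\Lambda')$ over all sublattices $\Lambda'\subset\Lambda$ of index $\ell$. Pairs are rescaled as before. If $\psi$ has mean zero, then
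\begin{equation}\label{gap}
\|T_\ell\psi\|_2\ll\ell^{-1/2}\|\psi\|_2,
\end{equation}
uniformly in $k$.

We recall why. We have $X(k)=\PGL_n(\Q)\backslash\PGL_n(\A)/K$, where $K$ is the image of a subgroup of $\GL_n(\widehat\Z)$ with surjective determinant. By strong approximation, the only $K$-invariant functions fixed by $\SL_n(\Q_\ell)$ are the constants. So the functions of mean zero are spherical vectors in a unitary representation of $\PGL_n(\Q_\ell)$ without nonzero $\SL_n(\Q_\ell)$-invariant vectors. For $n\geq3$, the matrix coefficients of spherical unit vectors in any such representation are $O(\ell^{-1/2})$ at $\mathrm{diag}(\ell,1,\dots,1)^{\pm1}$, by \cite[Theorem 1.1]{Oh}. This is \eqref{gap}.

Let $\pbf=(p_1,p_2,\ell_1,\ell_2)$ consist of four distinct primes, with $p_i\in\Pcal$ and $\ell_j\in\Pcal'$. Let $K_\pbf(\Lambda)$ be the average of
\begin{equation}\label{product}
\prod_{i,j\in\{1,2\}}\varphi(\Lambda_i\cap\Lambda_j')
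\end{equation}
over all sublattices $\Lambda_1,\Lambda_2,\Lambda_1',\Lambda_2'$ of $\Lambda$ of respective indices $p_1,p_2,\ell_1,\ell_2$.

\begin{lem}\label{four cycle}
If $|\varphi|\leq1$ and $\mu(\varphi)=0$, then $\int_X|K_\pbf|\,d\mu\ll P^{-1}$.
\end{lem}

\begin{proof}
Define $\psi$ on $X(p_1p_2)$ by $\psi(\Lambda,\Lambda_1\cap\Lambda_2)=\varphi(\Lambda_1)\varphi(\Lambda_2)$. Its mean is $\mu(T_{p_1}\varphi\cdot T_{p_2}\varphi)$, which is $O(P^{-1})$ by \eqref{gap} with $k=1$. Applying \eqref{gap} with $k=p_1p_2$ then gives $\|T_{\ell_j}\psi\|_2\ll P^{-1/2}$. Finally, $K_\pbf(\Lambda)$ is the average of $T_{\ell_1}\psi\cdot T_{\ell_2}\psi$ over the fibre above $\Lambda$, and the Cauchy--Schwarz inequality gives the result.
\end{proof}

\section{Sums over matrices}\label{sec counting}

Fix a family $\Gcal\subset\Fcal(H)$. In type (I), put $a=-a_1$ and $t=a_1^2-2a_2$, and let
\[
\Scal=\{A\in\Mat_n(\Z) : \tr A=a,\ \tr(A^2)=t\}.
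\]
In type (II), let $\Scal$ be the set of $A\in\Mat_n(\Z)$ with $\det A=(-1)^na_n$. In both cases, $\Scal$ contains every integer matrix whose characteristic polynomial is in $\Gcal$.

We call a function $\xi$ on $\Mat_n(\Z/Q\Z)$ \emph{balanced} if $|\xi|\leq1$ and
\[
\sum_{\gamma\in\SL_n(\Z/Q\Z)}\xi(\gamma A\gamma^{-1})=0\qquad\text{for all }A.
\]
We need cancellation in sums of balanced functions over $\Scal$.

\subsection{A theta series} Fix a smooth function $w\colon\R\to[0,1]$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. On the affine space $\tr A=a$, we use the $m=n^2-1$ entries $A_{ij}$ with $(i,j)\neq(n,n)$ as coordinates. For $R\geq H$ and $x\in\R$, put
\begin{equation}\label{theta}
W_R(A)=\prod_{(i,j)\neq(n,n)}w(A_{ij}/R),\qquad
\Theta(x)=\sum_{\substack{A\in\Mat_n(\Z)\\ \tr A=a}}\xi(A)W_R(A)\,e\bigl(x\tr(A^2)\bigr).
\end{equation}
Since $|a|\leq R$, all entries of $A$ are $O(R)$ on the support of $W_R$.

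\begin{prop}\label{theta bound}
If $\xi$ is balanced modulo $Q$, then $\Theta(x)\ll Q^{35}R^{n^2-7/2}$, uniformly in $x$ and $a$.
\end{prop}

\begin{proof}
The trivial bound $O(R^m)$ suffices if $Q>R^{1/14}$, so we assume $Q\leq R^{1/14}$. By Dirichlet's theorem we can write
\[
x=\frac bq+z,\qquad (b,q)=1,\qquad q\leq R^{8/7},\qquad|z|\leq\frac1{qR^{8/7}}.
\]

Suppose first that $q\leq R^{6/7}$. The derivatives of order $k$ of $h(A)=W_R(A)e(z\tr(A^2))$ are $O_k\bigl((R^{-1}+|z|R)^k\bigr)$, and
\[
qQ\,(R^{-1}+|z|R)\leq2R^{-1/14}.
\]
Integration by parts gives $\widehat h(v/qQ)\ll_kR^m(R^{1/14}|v|)^{-k}$ for all nonzero $v\in\Z^m$. We apply Poisson summation in each residue class modulo $qQ$, with $k$ large, and find
\[
\Theta(x)=\frac{\widehat h(0)}{(qQ)^m}\sum_{\substack{A\in\Mat_n(\Z/qQ\Z)\\ \tr A=a}}\xi(A)\,e\Bigl(\frac{b\tr(A^2)}q\Bigr)+O(1).
\]
Conjugation by $\SL_n(\Z/qQ\Z)$ preserves both the range of summation and $\tr(A^2)$. This group surjects onto $\SL_n(\Z/Q\Z)$ and $\xi$ is balanced, so the sum vanishes.

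Suppose now that $R^{6/7}<q\leq R^{8/7}$. We fix all coordinates except the six $A_{ij}$ with $i\neq j$ and $i,j\leq3$, and we fix the residues of these six modulo $Q$. There are $O(Q^6R^{m-6})$ choices. The six variables enter $\tr(A^2)$ only through $2(A_{12}A_{21}+A_{13}A_{31}+A_{23}A_{32})$. So the remaining sum is a bounded factor times a product of three sums of the form
\[
\sum_{u\equiv u_0,\ v\equiv v_0\ (\mathrm{mod}\ Q)}w(u/R)\,w(v/R)\,e(2xuv).
\]
We sum over $u$ by parts and put $k=2Qv$. Since $|z|\leq q^{-2}$, each of these sums is
\[
\ll\sum_{|k|\leq4QR}\min\bigl(R,\ \mathrm{dist}(kx,\Z)^{-1}\bigr)\ll\Bigl(\frac{QR}q+1\Bigr)(R+q\log 2q)\ll QR^{8/7}\log R;
\]
see the proof of \cite[Lemma 3.1]{Dav} for the middle inequality. Hence
\[
\Theta(x)\ll Q^9R^{m-18/7}(\log R)^3\ll Q^9R^{m-5/2}.\qedhere
\]
\end{proof}

\subsection{Balanced sums} The following statement is all that we will use about $\Scal$.

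\begin{prop}\label{counting}
There are constants $0<c\leq1\leq C$, depending only on $n$, with the following property. For each $R\geq H$ there is a function $W_R\colon\Scal\to[0,1]$, equal to $1$ when $\|A\|\leq R$, such that
\[
\sum_{A\in\Scal}W_R(A)\ll R^{n^2-\kappa+\epsilon}\qquad\text{and}\qquad\sum_{A\in\Scal}\xi(A)W_R(A)\ll Q^CR^{n^2-\kappa-c}
\]
for all $Q$ and all balanced functions $\xi$ modulo $Q$.
\end{prop}

\begin{proof}
In type (I), we take $W_R$ from \eqref{theta}. The second sum equals $\int_0^1\Theta(x)e(-tx)\,dx$, so it is bounded by Proposition \ref{theta bound}. For the first sum, we choose the entries other than $A_{11},A_{nn},A_{12},A_{21}$, in $O(R^{n^2-4})$ ways. The trace determines $A_{nn}$ from $A_{11}$. The equation $\tr(A^2)=t$ then expresses $2A_{12}A_{21}$ as a quadratic polynomial in $A_{11}$ with leading coefficient $-2$. This polynomial vanishes for at most two values of $A_{11}$, each of which gives $O(R)$ pairs $(A_{12},A_{21})$. Each of the other $O(R)$ values gives $O(R^\epsilon)$ pairs, by the divisor bound.

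In type (II), we let $W_R$ be the indicator function of $\|A\|\leq R$. By the lattice point theorem of Nevo--Sarnak \cite{NS} and Gorodnik--Nevo \cite{GN}, there is a constant $c>0$ such that
\[
\#\{A\in\SL_n(\Z) : \|A\|\leq R,\ A\equiv A_0\bmod Q\}=\frac{V(R)}{\#\SL_n(\Z/Q\Z)}+O(R^{n^2-n-c}),
\]
uniformly in $Q$ and $A_0\in\SL_n(\Z/Q\Z)$. Here $V(R)\asymp R^{n^2-n}$ is the normalized volume of the ball. Changing the sign of one row gives the same count for determinant $-1$. The case $Q=1$ is the first bound. The second follows because a balanced function sums to zero over the matrices of any given determinant.
\end{proof}

\subsection{The mean of the box sum} From now on we take
\[
P=H^\eta,\qquad\eta=\frac c{4C+1}\leq\frac15.
\]
For $0<\beta\leq1$, let $U_\beta\subset G$ be the open ball of radius $\beta$ about the identity. The roots of any $f\in\Fcal(H)$ have absolute value at most $2H$, so $\|\alpha\|\ll H$. Let $\Omega_\beta\subset\Xcal$ be the set of pairs $(\Lambda,A)$ such that
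\[
\Lambda\in X_{c_1\beta},\qquad\|A\|\leq H/c_1,\qquad\det(x-A)\in\Gcal.
\]
We choose $c_1=c_1(n)>0$ small enough that $(u\Lambda,u\alpha u^{-1})\in\Omega_\beta$ whenever $f\in\Gcal$ is irreducible, $\Ocal\supseteq\Z[\alpha]$, $\Lambda\in Y_\Ocal\cap X_\beta$ and $u\in U_1$.

\begin{prop}\label{mean}
If $\varphi\colon X\to[-1,1]$ is continuous and $\mu(\varphi)=0$, then
\[
\int_{\Omega_\beta}\Bcal_\varphi\,d\widetilde\mu\ll\beta^{-n^3}M^4H^{n^2-\kappa-\eta/2}.
\]
\end{prop}

\begin{proof}
Let $\Lambda\in X_{c_1\beta}$, and write $\Lambda=g\Z^n$ as in \eqref{reduction}. Put $R=c_2\beta^{-n}H$, with $c_2=c_2(n)\geq1$ large. Each point of $\Omega_\beta$ above $\Lambda$ is then of the form $(\Lambda,gAg^{-1})$, with $A\in\Scal$ and $\|A\|\leq R$. Since $\Bcal_\varphi\geq0$, the sum of $\Bcal_\varphi$ over these points is at most
\[
\Sigma(\Lambda)=\sum_{A\in\Scal}W_R(A)\,\Bcal_\varphi(\Lambda,gAg^{-1})=\sum_{\pbf}\sum_{A\in\Scal}W_R(A)\,\xi_\pbf(A).
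\]
Here we have expanded the square in \eqref{box}. The tuple $\pbf=(p_1,p_2,\ell_1,\ell_2)$ runs over $\Pcal^2\times\Pcal'^2$, and $\xi_\pbf(A)$ is the sum of \eqref{product} over $\Lambda_i\in\Hcal_{p_i}(\Lambda,gAg^{-1})$ and $\Lambda_j'\in\Hcal_{\ell_j}(\Lambda,gAg^{-1})$. We have $|\xi_\pbf|\leq n^4$. So the $O(M^3)$ tuples with a repeated prime contribute $O(M^3R^{n^2-\kappa+\epsilon})$.

Assume that the four primes are distinct, and let $Q\leq64P^4$ be their product. Then $\xi_\pbf(A)$ depends only on $A$ modulo $Q$. Let $r(A)\leq n^4$ be the number of its terms, which is invariant under conjugation. Conjugating $A$ by $\gamma\in\SL_n(\Z/Q\Z)$ moves the four sublattices by $\gamma$, acting on $\Lambda/Q\Lambda$. By the Chinese remainder theorem, this group is transitive on the quadruples of sublattices of indices $p_1,p_2,\ell_1,\ell_2$. So the average of $\xi_\pbf(\gamma A\gamma^{-1})$ over $\gamma$ is $r(A)K_\pbf(\Lambda)$, and the function
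\[
A\longmapsto\frac{\xi_\pbf(A)-r(A)K_\pbf(\Lambda)}{2n^4}
\]
is balanced. Proposition \ref{counting} now gives
\[
\Sigma(\Lambda)\ll R^{n^2-\kappa+\epsilon}\Bigl(M^3+\sum_{\pbf\ \text{distinct}}|K_\pbf(\Lambda)|+M^4P^{4C}R^{-c}\Bigr).
\]
By the choice of $\eta$, we have $P^{4C}R^{-c}\leq P^{-1}$. We integrate the right-hand side over $\Lambda$ and apply Lemma \ref{four cycle}. The result is $O(M^4R^{n^2-\kappa+\epsilon}P^{-1}\log P)$, and we take $\epsilon=\eta/4$.
\end{proof}

\section{Twisted periods}\label{sec periods}

\subsection{One test function} We first bound the total volume of the packets on which a given function has a large period.

\begin{prop}\label{one function}
Fix $\theta>0$ and let $\beta=H^{-\theta}$. Let $\|\varphi\|_{\Lip}\leq1$ and $\mu(\varphi)=0$. Call a pair $(f,\Ocal)$ \emph{bad for $\varphi$} if $f\in\Gcal$ is irreducible and rich, $\Ocal\supseteq\Z[\alpha]$, and $|\int\varphi\chi\,d\nu_\Ocal|\geq3\beta$ for some character $\chi$. If $H$ is large in terms of $n$ and $\theta$, then
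\[
\sum_{(f,\Ocal)\ \mathrm{bad}}\vol(Y_\Ocal)\ll\beta^{-2n^3}H^{n^2-\kappa-\eta/2}.
\]
\end{prop}

\begin{proof}
Let $(f,\Ocal)$ be bad. Since $|\disc\Ocal|\ll H^{n(n-1)}$, Lemma \ref{volume} gives $\nu_\Ocal(X\smallsetminus X_\beta)\leq\beta$ for large $H$. For $u\in U_\beta$ we have $d(u\Lambda,\Lambda)\leq\beta$, so the function $\varphi_u(\Lambda)=\varphi(u\Lambda)$ has a twisted period of absolute value at least $2\beta$. Moreover $\Bcal_{\varphi_u}(\Lambda,\alpha)=\Bcal_\varphi(u\Lambda,u\alpha u^{-1})$.

We apply \eqref{unfolding} to $\Psi=1_{\Omega_\beta}\Bcal_\varphi$. By Proposition \ref{amplification} for $\varphi_u$, the inner integral is at least $(\beta M/2)^4$ on the image of $U_\beta$ in $G/T$. This image has measure $\gg\beta^{n^2}$, because $U_\beta$ has Haar measure $\gg\beta^{n^2}$ and meets each coset of $T$ in a set of bounded measure. Therefore
\[
\int_{\Xcal(f,\Ocal)\cap\Omega_\beta}\Bcal_\varphi\,d\widetilde\mu\gg\beta^{n^2+4}M^4\vol(Y_\Ocal).
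\]
The sets $\Xcal(f,\Ocal)$ are disjoint, so we can sum over the bad pairs and use Proposition \ref{mean}. Finally, $n^3+n^2+4\leq2n^3$.
\end{proof}

\subsection{All test functions} Both theorems of the introduction will follow from the next one.

\begin{thm}\label{general}
There is a constant $0<\delta_0\leq1$, depending only on $n$, such that all but $O(H^{-\delta_0}\#\Gcal)$ of the polynomials $f\in\Gcal$ are irreducible and have the following property. Every order $\Ocal\supseteq\Z[\alpha]$ with $|\disc\Ocal|\geq H^{n(n-1)-\delta_0}$ satisfies $\Delta(\Ocal)\leq H^{-\delta_0}$.
\end{thm}

\begin{proof}
Let $\sigma=H^{-\theta_1}$, where $\theta_1>0$ will be chosen below. If $g$ and $g'$ satisfy the bounds in \eqref{reduction} and $\|g-g'\|$ is less than a small multiple of $\sigma^2$, then $d(g\Z^n,g'\Z^n)\leq\sigma$. So $X_\sigma$ is covered by balls of radius $\sigma$ with centres $x_1,\dots,x_J$, where $J\ll\sigma^{-C_1}$ and $C_1=n^2(n+1)$. Put
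\[
h_j(x)=\max\Bigl(0,\min\Bigl(1,2-\frac{d(x,x_j)}\sigma\Bigr)\Bigr),\qquad
\varphi_j=\frac{h_j}{\max(1,\sum_ih_i)},\qquad\varphi_0=1-\sum_{j=1}^J\varphi_j.
\]
These functions take values in $[0,1]$. For $j\geq1$ we have $\|\varphi_j\|_{\Lip}\leq L$, where $L=(J+1)/\sigma$. The function $\varphi_0$ vanishes on $X_\sigma$, so $\mu(\varphi_0)\ll\sigma$.

Let $\beta=\sigma^{2C_1+3}$, so that $3\beta JL\leq\sigma$ for large $H$. Consider a pair $(f,\Ocal)$, with $f\in\Gcal$ irreducible and rich, that is not bad for any of the $J$ functions $(\varphi_j-\mu(\varphi_j))/L$. For every character $\chi$ we then have
\begin{equation}\label{partition}
\sum_{j=1}^J\left|\int\bigl(\varphi_j-\mu(\varphi_j)\bigr)\chi\,d\nu_\Ocal\right|\leq\sigma.
\end{equation}
Taking $\chi=1$ shows that $\nu_\Ocal(\varphi_0)\ll\sigma$. If $\|\varphi\|_{\Lip}\leq1$, then
\[
\Bigl|\varphi-\sum_{j=1}^J\varphi(x_j)\varphi_j\Bigr|\leq2\sigma+\varphi_0,
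\]
and the right-hand side has integral $O(\sigma)$ against both $\mu$ and $\nu_\Ocal$. Together with \eqref{partition}, this gives $\Delta(\Ocal)\ll\sigma$.

By Proposition \ref{one function}, the pairs that are bad for at least one of the $J$ functions have total volume
\[
\ll J\beta^{-2n^3}H^{n^2-\kappa-\eta/2}\ll H^{n^2-\kappa-\eta/4},
\]
provided that $\theta_1$ is small enough in terms of $n$. Take $\delta_0=\min(\eta/8,\theta_1/2)$. By Lemma \ref{volume}, an order with $|\disc\Ocal|\geq H^{n(n-1)-\delta_0}$ has $\vol(Y_\Ocal)\gg H^{n(n-1)/2-\delta_0}$. Since $n^2-n(n-1)/2=N$, the number of $f$ that form a bad pair with such an order is
\[
\ll H^{N-\kappa-\eta/4+\delta_0}\ll H^{-\delta_0}\#\Gcal.
\]
By Lemma \ref{typical} below, the same bound holds for the number of $f$ that are reducible or not rich.
\end{proof}

\subsection{Two lemmas on polynomials}

\begin{lem}\label{typical}
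Let $0<\theta\leq1$. In a family $\Gcal$,
\begin{enumerate}
\item the proportion of reducible polynomials is $O(H^{-2})$;
\item the proportion of $f$ with $|\disc f|\leq H^{n(n-1)-\theta}$ is $O(H^{-\theta/n})$;
\item the proportion of $f$ that are not rich is $O(1/M)$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $f=f_1f_2$ with $f_1,f_2$ monic, where $f_1$ has degree $1\leq k\leq n/2$. The $i$-th coefficient of either factor is $O(H^i)$. In type (I), the first two coefficients of $f_2$ are determined by $f_1$. In type (II), both constant terms are $\pm1$. In each case there are $O(H^{N-\kappa-k(n-k)})$ choices, which proves (1).

For the other two statements, let $j=n$ in type (I) and $j=n-1$ in type (II). We fix all coefficients except $a_j$. As a polynomial in $a_j$, the discriminant has degree $n(n-1)/j\leq n$. Its leading coefficient is $\pm n^n$ in type (I) and $\pm(n-1)^{n-1}$ in type (II). If $|\disc f|\leq H^{n(n-1)-\theta}$, then $a_j$ lies within $H^{j-\theta/n}$ of a root of this polynomial. This proves (2).

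Let $p>n$ be a prime. The number $r_p(f)\leq n$ of simple roots of $f$ modulo $p$ depends only on $a_j$ modulo $p$. Each nonzero $\rho\in\Z/p\Z$ is a root of $f$ for exactly one residue of $a_j$. It is then a simple root, unless it is also a root of $f'$ in type (I), or of $xf'-f$ in type (II). These polynomials do not involve $a_j$ and are nonzero modulo $p$. So the mean of $r_p$ over the residues of $a_j$ is $1+O(1/p)$.

As $a_j$ runs over $[-H^j,H^j]$, the covariance of $r_p$ and $r_{p'}$ for distinct $p,p'\leq4P$ is $O(P^2/H^2)$, by the Chinese remainder theorem. Hence $M_1(f)$ and $M_2(f)$ have mean at least $(1-o(1))M$, and variance $\ll M+M^2P^2/H^2\ll M$. Chebyshev's inequality gives (3).
\end{proof}

\begin{lem}\label{index}
For $0<\theta\leq1$ there is a constant $\delta>0$ such that $O(H^{N-\delta})$ irreducible polynomials $f\in\Fcal(H)$ have $[\Ocal_F:\Z[\alpha]]>H^\theta$, where $F=\Q(\alpha)$.
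\end{lem}

\begin{proof}
Let $I>H^\theta$ be the index, so that $I^2\mid\disc f$, and put $L=H^{\theta/4n}$. By \cite[Theorem 4.4]{BSW}, there is a constant $c'>0$ such that $O(H^{N+\epsilon}L^{-c'})$ polynomials in $\Fcal(H)$ have a nonzero discriminant divisible by the square of a squarefree integer greater than $L$. So we may assume that the radical of $I$ is at most $L$. Then $I$ has a divisor $k$ with $H^{\theta/2}<k\leq H^\theta$. There are $O(LH^\epsilon)$ integers $k\leq H$ whose radical is at most $L$.

Fix such a $k$, and fix $a_1,\dots,a_{n-1}$. If $p^e\mid\disc f$, then $a_n$ lies within $p$-adic distance $(p^{-e}/|n^n|_p)^{1/(n-1)}$ of one of the $n-1$ roots of the discriminant. So the proportion of residues $a_n$ modulo $k$ with $k\mid\disc f$ is $O(k^{\epsilon-1/(n-1)})$. Summing over $k$, the remaining polynomials make up a proportion $O(LH^{2\epsilon-\theta/2(n-1)})$ of $\Fcal(H)$. This is a negative power of $H$ for small $\epsilon$.
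\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
The order $\Z[\alpha]$ has discriminant $\disc f$. We combine Theorem \ref{general} with Lemma \ref{typical}(2) for $\theta=\delta_0$, and take $\delta=\delta_0/n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The density of $\nu'$ with respect to $\nu_\Ocal$ is a sum of $k$ characters, with coefficients of absolute value one. This gives the bound in (1). A $T$-orbit is a coset of a closed subgroup of index $\#\mathrm{Pic}(\Ocal)$.

For (2), we argue as Michel--Venkatesh \cite{MV} do for Heegner points. By Parseval's identity,
\[
\sum_\chi\left|\int\varphi\chi\,d\nu_\Ocal\right|^2=\nu_\Ocal(\varphi^2)=\mu(\varphi^2)+O_\varphi(H^{-\delta}),
\]
and each term on the left is $O_\varphi(H^{-2\delta})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fields}]
Let $H'=2nH$, and call a field $F$ exceptional if $\Delta(\Ocal_F)>H'^{-\delta_0}$. If an irreducible $f\in\Fcal(H')$ satisfies
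\[
|\disc f|\geq H'^{\,n(n-1)-\delta_0/2}\qquad\text{and}\qquad[\Ocal_F:\Z[\alpha]]\leq H'^{\,\delta_0/4},
\]
then $|\disc\Ocal_F|\geq H'^{\,n(n-1)-\delta_0}$. The set $\Fcal(H')$ is a disjoint union of families of type (I). So Theorem \ref{general} and Lemmas \ref{typical} and \ref{index} show that $O(H^{N-\delta_1})$ polynomials in $\Fcal(H')$ define an exceptional field, for some $\delta_1>0$.

Suppose that $F$ is generated by an algebraic integer $\alpha$ whose conjugates have absolute value at most $H$. The minimal polynomials of the elements $\alpha+k$, for integers $|k|\leq H$, are distinct and lie in $\Fcal(H')$. Hence there are $O(H^{N-1-\delta_1})$ exceptional fields with $s(F)\leq H$. By \eqref{field count}, they form a proportion $O(H^{-\delta_1})$. Since $|\disc\Ocal_F|\leq(2H)^{n(n-1)}$, the theorem holds with $\delta=\min\bigl(\delta_1,\delta_0/(n(n-1))\bigr)$.
\end{proof}

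\begin{thebibliography}{ELMV11}

\bibitem[AE16]{AE} M.~Aka and M.~Einsiedler, \emph{Duke's theorem for subcollections}, Ergodic Theory Dynam. Systems 36 (2016).

\bibitem[BSW22]{BSW} M.~Bhargava, A.~Shankar and X.~Wang, \emph{Squarefree values of polynomial discriminants I}, Invent. Math. 228 (2022).

\bibitem[Bra47]{Bra} R.~Brauer, \emph{On the zeta-functions of algebraic number fields}, Amer. J. Math. 69 (1947).

\bibitem[DL23]{DL} N.-T.~Dang and J.~Li, \emph{Equidistribution and counting of periodic tori in the space of Weyl chambers}, arXiv preprint (2023).

\bibitem[Dav05]{Dav} H.~Davenport, \emph{Analytic methods for Diophantine equations and Diophantine inequalities}, 2nd ed., Cambridge University Press, 2005.

\bibitem[Duk88]{Duk} W.~Duke, \emph{Hyperbolic distribution problems and half-integral weight Maass forms}, Invent. Math. 92 (1988).

\bibitem[ELMV09]{ELMV1} M.~Einsiedler, E.~Lindenstrauss, P.~Michel and A.~Venkatesh, \emph{Distribution of periodic torus orbits on homogeneous spaces}, Duke Math. J. 148 (2009).

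\bibitem[ELMV11]{ELMV2} M.~Einsiedler, E.~Lindenstrauss, P.~Michel and A.~Venkatesh, \emph{Distribution of periodic torus orbits and Duke's theorem for cubic fields}, Ann. of Math. 173 (2011).

\bibitem[EV06]{EV} J.~Ellenberg and A.~Venkatesh, \emph{The number of extensions of a number field with fixed degree and bounded discriminant}, Ann. of Math. 163 (2006).

\bibitem[GN12]{GN} A.~Gorodnik and A.~Nevo, \emph{Counting lattice points}, J. Reine Angew. Math. 663 (2012).

\bibitem[Gow06]{Gow} W.~T.~Gowers, \emph{Quasirandomness, counting and regularity for 3-uniform hypergraphs}, Combin. Probab. Comput. 15 (2006).

\bibitem[Kha19]{Kha} I.~Khayutin, \emph{Arithmetic of double torus quotients and the distribution of periodic torus orbits}, Duke Math. J. 168 (2019).

\bibitem[LTZ24]{LTZ} R.~Lemke Oliver, J.~Thorner and A.~Zaman, \emph{An approximate form of Artin's holomorphy conjecture and non-vanishing of $L$-functions}, Invent. Math. 235 (2024).

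\bibitem[Lin68]{Lin} Yu.~V.~Linnik, \emph{Ergodic properties of algebraic fields}, Springer, 1968.

\bibitem[MV07]{MV} P.~Michel and A.~Venkatesh, \emph{Heegner points and non-vanishing of Rankin/Selberg $L$-functions}, in: Analytic number theory, Clay Math. Proc. 7 (2007).

\bibitem[NS10]{NS} A.~Nevo and P.~Sarnak, \emph{Prime and almost prime integral points on principal homogeneous spaces}, Acta Math. 205 (2010).

\bibitem[Oh02]{Oh} H.~Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113 (2002).

\bibitem[Ope26]{OAI} OpenAI, \emph{Equidistribution of primitive quartic torus packets for arbitrary orders}, preprint (2026), \url{https://github.com/openai/math}.

\bibitem[Ven10]{Ven} A.~Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010).

\end{thebibliography}
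\end{document}
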